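\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Kac--Ising models]{Kac--Ising Models: Laplacian Coupled Clusters and the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ferromagnetic Ising models are considered on $\ZZ^d$, $d\ge2$, with a Kac interaction of range $\gamma^{-1}$. In two dimensions, Cassandro, Marra and Presutti showed in the 1990s that the critical inverse temperature exceeds its mean field value $1$ by at least $(c_*-o(1))\gamma^2\ln\gamma^{-1}$. We prove the conjectured matching upper bound and locate the critical point up to an error $O(\gamma^2)$. For every $d\ge3$ we obtain the leading correction, of order $\gamma^d$, with its constant. We also prove the mean field law for the spontaneous magnetization beyond these error windows. The model resembles a network of mean field clusters coupled by a Laplacian, whose state is a deterministic profile plus a Gaussian fluctuation. The interaction need not be reflection positive or positive definite.
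\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kac potentials and the critical point}

Kac potentials \cite{KUH63,LP66} connect mean field theory with finite range statistical mechanics. Each spin interacts with about $\gamma^{-d}$ others, with total strength one, and the Curie--Weiss free energy is recovered as $\gamma\to0$. For $d\ge2$ and small fixed $\gamma$ there is a true phase transition, at an inverse temperature $\beta_c(\gamma)$. Cassandro and Presutti \cite{CP96} and Bovier and Zahradn\'{\i}k \cite{BZ97} proved that $\beta_c(\gamma)\to1$. The latter work gives $\beta_c(\gamma)\le1+\gamma^\kappa$ for an explicit $\kappa<1$.

The actual distance from the mean field value is much smaller. For $d=2$, Cassandro, Marra and Presutti \cite{CMP95,CMP97} proved
\[
\beta_c(\gamma)\ge1+(c_*-o(1))\gamma^2\ln\gamma^{-1}
\]
and related the correction to Wick ordering in the $\phi^4_2$ field theory. Their work, together with the crossover theory and simulations in \cite{LBB96}, leads to the conjecture that equality holds. The same shift appears in the convergence of the Glauber dynamics to the dynamical $\phi^4_2$ model \cite{MW17}, and of the Gibbs measure to the $\phi^4_2$ measure \cite{HI18}. These two results hold on a bounded rescaled torus and do not give long range order at fixed $\gamma$. To our knowledge the matching upper bound has remained open.

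Phase transitions for the continuum fields were established in \cite{GJS75,CGW22}. For reflection positive interactions in $d\ge3$, the infrared bound \cite{FILS78} bounds $\beta_c$ from above by a Green function. General Kac kernels are not reflection positive, and for $d=2$ that Green function is infinite. For $d>4$ the lace expansion applies to spread-out Ising models \cite{S07}. The corresponding critical point expansions for self-avoiding walk and percolation, above their upper critical dimensions, are in \cite{HS05}.

We prove the conjecture, with an error of optimal order, and treat all higher dimensions by the same argument. If $J$ is the normalized interaction and $D_\gamma=\gamma^2\sum_x|x|^2J(x)$, then Theorem \ref{thm:main} states that
\begin{equation}\label{eq:intro}
\beta_c(\gamma)=
\begin{cases}
1+\dfrac{2}{\pi D_\gamma}\gamma^2\ln\gamma^{-1}+O(\gamma^2),& d=2,\\[2mm]
1+\sum_{n\ge2}J^{*n}(0)+O(\gamma^{8d/7}),& d\ge3.
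\end{cases}
\end{equation}

\subsection{Mean field clusters and Laplacian fluctuations}

Our setting has a parallel in the analysis by Huang and Caines \cite{HC26} of games with a large mean field cluster at each node of a ring or torus, where neighboring clusters are coupled by a graph Laplacian. They split the cluster averages into two parts. One is a deterministic lattice system, which is controlled by comparison. The other is Gaussian, and its variance is computed from the Laplacian spectrum. On the $N\times N$ torus this variance carries a factor $\ln N$ and is inversely proportional to the cluster size \cite[Section 5]{HC26}.

A Kac model has the same structure. Cells of side comparable to $\gamma^{-1}$ are the clusters, and $1-J$ is the Laplacian. For $d=2$ a cluster has about $\gamma^{-2}$ spins and the relevant $N$ is about $\gamma^{-1}$, so the variance is of order $\gamma^2\ln\gamma^{-1}$. In the linear model of \cite{HC26} the variance is an error term. Here it enters the equation of the profile through the cubic term of $\tanh$ and moves the critical point, as anticipated in \cite{CMP95}. We justify this splitting on the ordered side of the transition, uniformly in the volume, and then deduce long range order.

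Several known ideas are used. The Gaussian part is separated by the variational method of Barashkov and Gubinelli \cite{BG20}, with Talagrand's inequality \cite{T96} in place of stochastic control. Short scale moments are estimated as in Chatterjee \cite{C07}. The energy identity for the profile is a lattice form of one due to Lassoued and Mironescu \cite{LM99}, and large clusters are glued by a density argument in the spirit of Pisztora \cite{P96}. Two steps are specific to this paper. We linearize only the part $J^2$ of the interaction and sum out the remainder by a cavity computation, so that $J$ may be indefinite. We also control the gluing by the magnetization in a uniform field, so that only free boundary conditions have to be analyzed.

Section \ref{sec:model} sets up the model and the Laplacian estimates. Section \ref{sec:profile} studies the deterministic profile, and Section \ref{sec:field} replaces the spins by a continuous field. Section \ref{sec:split} proves the splitting. Section \ref{sec:block} converts it into estimates for spins, and Section \ref{sec:crit} establishes \eqref{eq:intro}. Technical proofs are collected in Appendix A.

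{\bf Notation:} The positive constants $c,C$ depend only on $d$ and the function $\mathsf J$ below, and may vary between lines. We write $(\cdot,\cdot)$ and $|\cdot|_p$ for the inner product and the $\ell^p$ norm with respect to counting measure, $v_B$ for the average of $v$ over a set $B$, and $1$ for the identity matrix. Sums without a range are over $x\in\Lambda$. We put $\varepsilon=\gamma^{d/2}$ and always take $\gamma$ sufficiently small.

\section{The Kac--Ising model and its Laplacian}\label{sec:model}

\subsection{The model}

Fix $d\ge2$. We make the following assumption throughout.

(H1) The function $\mathsf J:\RR^d\to[0,\infty)$ is bounded, supported in $[-1,1]^d$ and almost everywhere continuous. It has integral one and is invariant under permutations and sign changes of the coordinates.

On $\ZZ^d$ define $J(0)=0$ and $J(x)=\mathsf J(\gamma x)/\sum_{y\ne0}\mathsf J(\gamma y)$ for $x\neq0$. Thus $J$ has total mass one and $J\le C\varepsilon^2$. For finite $\Lambda\subset\ZZ^d$ let $J_\Lambda=(J(x-y))_{x,y\in\Lambda}$. The Ising measure $\av{\cdot}_{\Lambda,b}$ with free boundary conditions gives $\sigma\in\{\pm1\}^\Lambda$ the weight
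\[
\exp\Big(\frac\beta2(\sigma,J_\Lambda\sigma)+b\sum\sigma_x\Big).
\]
We omit $b$ when it is zero. For $b>0$ let $m(\beta,b)=\lim_{\Lambda\uparrow\ZZ^d}\av{\sigma_0}_{\Lambda,b}$, and set
\[
m^*(\beta)=\lim_{b\downarrow0}m(\beta,b),\qquad \beta_c(\gamma)=\inf\{\beta:m^*(\beta)>0\}.
\]
We use three known facts.

(F1) (Griffiths' inequalities \cite{FV17}.) With nonnegative, possibly site dependent fields, $\av{\sigma_x}$ is nonnegative and nondecreasing in the fields and in $\Lambda$.

(F2) (Random cluster representation \cite{ACCN88,G06}.) Let $\PP_\Lambda$ be the free random cluster measure with cluster weight $2$ and edge parameters $1-e^{-2\beta J(x-y)}$. Giving its connected components independent uniform signs produces $\av{\cdot}_\Lambda$. For $\Lambda'\subset\Lambda$, the law of the edges inside $\Lambda'$, given all other edges, dominates $\PP_{\Lambda'}$. The limit $\PP_{\ZZ^d}$ exists and is translation invariant, and $m^*(\beta)\ge\PP_{\ZZ^d}(0\leftrightarrow\infty)$.

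(F3) (Mean field bound \cite[Theorem 2.1]{DT16}.) If $\beta>\beta_c$, then $m^*(\beta)^2\ge1-(\beta_c/\beta)^2$.

\subsection{The scaling regime}

Define
\begin{align*}
\beta_0&=1+\frac{2}{\pi D_\gamma}\gamma^2\ln\gamma^{-1},& a_\gamma&=\gamma^2 &&\text{if } d=2,\\
\beta_0&=1+\sum_{n\ge2}J^{*n}(0),& a_\gamma&=\gamma^{8d/7}&&\text{if } d\ge3 .
\end{align*}
Up to and including Theorem \ref{thm:mag}, limits are taken along a sequence $\gamma\to0$ on which the following holds.

(H2) $\beta=\beta_0+a$, where $a\to0$ and $a/a_\gamma\to\infty$.

Denote
\[
m_a=\sqrt{3a},\qquad z=1-a,\qquad \omega=\beta-z,\qquad
\vartheta=\begin{cases}\gamma^2a^{-1},&d=2,\\ \gamma^da^{-7/8},&d\ge3.\end{cases}
\]
We have $c\varepsilon^2\le\beta_0-1\le C\varepsilon^2\ln\gamma^{-1}$. For $d\ge3$ this follows from $|J|_2^2\ge c\gamma^d$ and Lemma \ref{lem:poin} (ii) below. Hence (H2) gives
\begin{equation}\label{eq:scales}
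\vartheta\to0,\qquad a+\varepsilon^2\le C\omega,\qquad \omega^2=o(a),\qquad \varepsilon^5\ln^3\gamma^{-1}=o(a^2).
\end{equation}

Let $\xi$ be the power of $2$ with $1\le\gamma\sqrt a\,\xi<2$. It plays the role of the correlation length. A \emph{box} is a product of integer intervals, each of length at least $4/\gamma$. A box is \emph{admissible} if it is a union of dyadic cubes of side $\xi$. Every $o(\cdot)$ below is uniform over admissible boxes $\Lambda$.

\subsection{The Laplacian and its Green function}

A function on $\Lambda$ is extended by zero, and its Dirichlet energy is
\[
\cD(v)=(v,(1-J_\Lambda)v)=\frac12\sum_{x,y\in\ZZ^d}J(x-y)(v_x-v_y)^2 .
\]
Set $G_\Lambda=(1-zJ_\Lambda)^{-1}$ and $g=\sum_{n\ge0}z^nJ^{*(n+2)}$. Then $0\le J_\Lambda^2G_\Lambda(x,y)\le g(x-y)$. The next three lemmas are proved in Appendix A.

\begin{lemma}\label{lem:poin}
{\rm(i)} For a box $Q$ with longest side $\ell$ and any $w\in\RR^Q$,
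\[
\sum_{x\in Q}(w_x-w_Q)^2\le C(\gamma\ell)^2\sum_{x,y\in Q}J(x-y)(w_x-w_y)^2 .
\]
In particular, $J_Q$ is irreducible.

{\rm(ii)} We have $1-|\hat J(k)|\ge c\min(1,|k|^2/\gamma^2)$ on $[-\pi,\pi]^d$, and $|J^{*n}|_\infty\le C\gamma^dn^{-d/2}$ for $n\ge1$.
\end{lemma}

\begin{lemma}\label{lem:green}
{\rm(i)} For $\ell\ge1/\gamma$, we have $\ell^{-d/8}|g|_8\le C\vartheta a(\ell/\xi)^{-1/4}$.

{\rm(ii)} We have $g(0)\le C\min(\varepsilon^2\ln\gamma^{-1},\ \vartheta a^{7/8},\ \omega)$.

{\rm(iii)} For admissible $\Lambda$, we have $\sum(G_\Lambda(x,x)-\beta_0)^2=o(a^2|\Lambda|)$.
\end{lemma}

The third lemma is an estimate of Combes--Thomas type \cite{CT73}.

\begin{lemma}\label{lem:ct}
Let $H$ be a symmetric matrix on $\Lambda$ with eigenvalues at most $1/2$ and with $|H(x,y)|\le C\varepsilon^2\mathbf 1_{|x-y|_\infty\le2/\gamma}$. For every diagonal matrix $T$ with entries in $[0,1]$, the matrix $1-HT$ is invertible and
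\[
|(1-HT)^{-1}(x,y)-\mathbf 1_{x=y}|\le C\varepsilon^2e^{-c\gamma|x-y|}.
\]
In particular, the rows of $(1-HT)^{-1}$ are bounded in $\ell^1$.
\end{lemma}

\section{The deterministic profile}\label{sec:profile}

For admissible $\Lambda$ define
\[
\cE(v)=\frac12\cD(v)+\sum\Big(\frac{v_x^4}{12}-\frac{av_x^2}2\Big)
=\frac12\cD(v)+\frac1{12}\sum\big[(v_x^2-m_a^2)^2-m_a^4\big].
\]
Replacing $v$ by $\min(|v|,m_a)$ does not increase $\cE$. We may therefore fix a minimizer $u$ over $\RR^\Lambda$ such that
\begin{equation}\label{eq:EL}
0\le u\le m_a,\qquad J_\Lambda u=(1-a)u+u^3/3 .
\end{equation}

\begin{lemma}\label{lem:profile}
For each $\delta\in(0,1)$ there is an integer $K$, independent of $\gamma$, with the following property. If all sides of $\Lambda$ are at least $4K\xi$, then $u>0$ on $\Lambda$, and $u\ge(1-\delta)m_a$ on the box $\Lambda^\circ=\{x:\operatorname{dist}_\infty(x,\Lambda^c)>K\xi\}$. Moreover, for all $v\in\RR^\Lambda$ and $w=v/u$,
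\begin{equation}\label{eq:LM}
\cE(v)-\cE(u)=\frac14\sum_{x,y\in\Lambda}J(x-y)u_xu_y(w_x-w_y)^2+\frac1{12}\sum(v_x^2-u_x^2)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q\subset\Lambda$ be a cube of side $K\xi$. The test function $\operatorname{dist}_\infty(\cdot,Q^c)$ shows that the top eigenvalue of $J_Q$ is at least $1-Ca/K^2$. Choose $K$ so that this is at least $1-\delta a$. Let $\chi\ge0$ be a corresponding eigenvector with maximum $(1-\delta)m_a$. Then on $\Lambda$,
\[
J_\Lambda\chi\ge(1-\delta a)\chi\ge(1-a)\chi+\chi^3/3 .
\]
Small multiples of $\chi$ have negative energy, so $u\ne0$. By \eqref{eq:EL} and irreducibility, $u>0$.

Let $t=\max\chi/u$, attained at $x$. The inequality $J_\Lambda\chi\le tJ_\Lambda u$ at $x$ gives $t^3u_x^3\le tu_x^3$. Hence $t\le1$ and $u\ge\chi$. By translating $Q$ we can place the maximum of $\chi$ at any point of $\Lambda^\circ$, which proves the lower bound.

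Finally, expanding the square gives
\[
\cD(uw)=\frac12\sum_{x,y\in\Lambda}J(x-y)u_xu_y(w_x-w_y)^2+\sum w_x^2u_x\,(u-J_\Lambda u)_x .
\]
By \eqref{eq:EL} the last sum equals $\sum v_x^2(a-u_x^2/3)$. This yields $\cE(u)=-\sum u_x^4/12$ and \eqref{eq:LM}.
\end{proof}

\section{Reduction to a continuous field}\label{sec:field}

In Sections \ref{sec:field}--\ref{sec:block} we abbreviate $J_\Lambda$ to $J$ in matrix expressions, where $\Lambda$ is admissible. Write
\[
\beta J=J^2+R,\qquad \rho_x=(1-R)^{-1}(x,x)-1 .
\]
The spectrum of $R$ lies in $[-3,1/2]$. So Lemma \ref{lem:ct} applies to $R$, and $|\rho_x|\le C\varepsilon^2$.

For $q\in(-1,1)^\Lambda$ let $\EE_q$ denote expectation for independent spins with means $q_x$, and define
\[
F(q)=\ln\EE_q\exp\Big(\frac12(\sigma-q,R(\sigma-q))\Big).
\]

\begin{lemma}\label{lem:cavity}
For all $q\in(-1,1)^\Lambda$,
\[
\Big|F(q)-F(0)+\frac12\sum\rho_xq_x^2\Big|\le C\varepsilon\sum(q_x^4+\varepsilon^4).
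\]
\end{lemma}

\begin{proof}
See Appendix A.
\end{proof}

We apply the Hubbard--Stratonovich transformation to $J^2$ only. Let $\sigma$ have law $\av\cdot_\Lambda$, let $\mathsf n$ be an independent standard Gaussian vector, and put
\begin{equation}\label{eq:phi}
\eta=J\sigma+\mathsf n,\qquad \varphi=(1-R)^{-1}J\eta .
\end{equation}
We keep the notation $\av\cdot_\Lambda$ for the joint law. Define
\[
e(\lambda)=1-(2\beta-z)\lambda+(\beta/z)\lambda^2,\qquad \mu=\omega/z-\omega^2 .
\]
Comparing coefficients gives
\begin{equation}\label{eq:factor}
(1-\beta\lambda)(1-\beta\lambda+\lambda^2)+\mu\lambda^2=(1-z\lambda)e(\lambda).
\end{equation}
The coefficients of $e$ differ from those of $1-\lambda+\lambda^2$ by $O(\omega)$, and $\mu=\beta_0-1+2a+o(a)$ by \eqref{eq:scales}. We further set
\[
\cA=(1-zJ)e(J)(1-R)^{-2},\qquad p_x(t)=\frac{t^4}{12}+\frac{\rho_x-\mu}2t^2,\qquad \tau=\omega^{1/4}.
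\]
The matrix $\cA$ is positive definite.

\begin{lemma}\label{lem:density}
The density of $\eta$ is proportional to $\exp(-\frac12(\eta,\cA\eta)-\cV(\varphi))$, where
\begin{equation}\label{eq:V}
\sum\big[h_x(\varphi_x)-C\varepsilon^5\big]\le\cV(\varphi)\le\sum\big[p_x(\varphi_x)+C(\varphi_x^6+\varepsilon\varphi_x^4+\varepsilon^5)\big].
\end{equation}
Here the $h_x$ are even $C^1$ functions satisfying
\begin{equation}\label{eq:h}
\begin{gathered}
h_x(t)\ge p_x(t)-C(t^6+\varepsilon t^4),\qquad |h_x'(t)|\le C|t|\qquad(t\in\RR),\\
h_x'(t)\ge2a^{3/2}\qquad(t\ge\tau/2).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The density of $\eta$ is proportional to $\exp(-|\eta|_2^2/2+W)$, where
\[
W=\ln\EE_0\exp\big((J\eta,\sigma)+\tfrac12(\sigma,R\sigma)\big).
\]
On $[-1,1]$ let $I(t)=\int_0^t\tanh^{-1}s\,ds$ and $U(t)=I(t)-t^2/2$. Then $U$ is convex and $t^4/12\le U(t)\le t^4/12+Ct^6$. Define
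\[
\cU=\min_{q\in[-1,1]^\Lambda}\Big[\frac12(q-\varphi,(1-R)(q-\varphi))+\sum U(q_x)\Big].
\]
The minimizer $q$ is interior, since $U'(\pm1)=\pm\infty$, and it satisfies $\tanh^{-1}q=J\eta+Rq$. The density of $\EE_q$ with respect to $\EE_0$ is $\exp((\tanh^{-1}q,\sigma-q)+\sum I(q_x))$. Therefore
\[
W=(J\eta,q)+\tfrac12(q,Rq)-\sum I(q_x)+F(q)=\tfrac12(\varphi,(1-R)\varphi)-\cU+F(q).
\]
By \eqref{eq:factor}, $|\eta|_2^2-(\varphi,(1-R)\varphi)+\mu|\varphi|_2^2=(\eta,\cA\eta)$. So the density has the stated form, with
\[
\cV=\cU-F(q)+F(0)-\mu|\varphi|_2^2/2 .
\]

We have $\cU\ge\sum[(q_x-\varphi_x)^2/4+q_x^4/12]$, and Young's inequality gives
\[
|\rho_x(q_x^2-\varphi_x^2)|\le C\varepsilon\big[(q_x-\varphi_x)^2+q_x^4+\varepsilon^4\big].
\]
Together with Lemma \ref{lem:cavity} this yields
\begin{equation}\label{eq:VU}
\Big|\cV-\cU-\frac12\sum(\rho_x-\mu)\varphi_x^2\Big|\le C\varepsilon\,\cU+C\varepsilon^5|\Lambda| .
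\end{equation}
Taking the truncation of $\varphi$ to $[-1,1]$ as a competitor gives $\cU\le\sum(\varphi_x^4/12+C\varphi_x^6)$. The upper bound in \eqref{eq:V} follows.

For the lower bound, $\cU\ge\sum f(\varphi_x)$ with $f(t)=\min_{s\in\RR}[(s-t)^2/4+s^4/12]$. By \eqref{eq:VU} we may take
\[
h_x(t)=(1-C\varepsilon)f(t)+(\rho_x-\mu)t^2/2 .
\]
The function $f$ is even, convex and $C^1$, with $f(0)=0$ and $|f'(t)|\le|t|/2$. The tangent line of $s^4$ at $t$ gives $f(t)\ge t^4/12-t^6/9$. For $t>0$ we also have $f'(t)\ge f(t)/t\ge c\min(t^3,t)$. Since $|\rho_x-\mu|\le C\omega=o(\tau^2)$, it follows that $h_x'\ge c\tau^3\ge2a^{3/2}$ on $[\tau/2,\infty)$.
\end{proof}

Let $\eta^0$ be a centered Gaussian vector with covariance $\cA^{-1}$, and let $Z=(1-R)^{-1}J\eta^0$. The covariance of $Z$ is $\Gamma=e(J)^{-1}J^2G_\Lambda$. Denote
\[
M_x=\Gamma(x,x)+\rho_x-\mu .
\]
Part (ii) of the next lemma is the cancellation that determines $\beta_0$.

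\begin{lemma}\label{lem:cov}
{\rm(i)} We have $\Gamma(x,x)\le2g(0)$. For every $x\in\Lambda$ and every cube $Q\subset\Lambda$ of side $\ell\ge1/\gamma$,
\[
\Big(|Q|^{-1}\sum_{y\in Q}|\Gamma(x,y)|^8\Big)^{1/8}\le C\vartheta a(\ell/\xi)^{-1/4}.
\]

{\rm(ii)} We have $\sum(M_x+2a)^2=o(a^2|\Lambda|)$.
\end{lemma}

\begin{proof}
(i) The first bound holds because $e\ge1/2$ on $[-1,1]$. By Lemma \ref{lem:ct} with $H=1-e(J)$, the rows of $e(J)^{-1}$ are bounded in $\ell^1$. So $|\Gamma(x,\cdot)|_8\le C|g|_8$, and Lemma \ref{lem:green} (i) applies.

(ii) Let $e_0(\lambda)=1-z\lambda+\lambda^2$. Then
\[
\frac{\lambda^2}{(1-z\lambda)e_0}+\frac1{e_0}=\frac1{1-z\lambda}.
\]
On $[-1,1]$ we have $e=(1+O(\omega))e_0$ and $(1-\beta\lambda+\lambda^2)^{-1}=e_0^{-1}+\omega\lambda+O(\omega\lambda^2)$. Hence the symmetric matrix $\Gamma+(1-R)^{-1}-G_\Lambda-\omega J$ lies between $\pm C\omega J^2G_\Lambda$ as a quadratic form. Since $J$ vanishes on the diagonal,
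\[
|\Gamma(x,x)+\rho_x+1-G_\Lambda(x,x)|\le C\omega g(0)\le C\omega^2=o(a).
\]
Thus $M_x+2a=G_\Lambda(x,x)-\beta_0+o(a)$, and Lemma \ref{lem:green} (iii) completes the proof.
\end{proof}

\section{Estimate of the interaction between profile and fluctuation}\label{sec:split}

For $v\in\RR^\Lambda$, let $\bar v$ be its coordinatewise truncation to $[-\tau,\tau]$. For $b=0$ the next theorem says that $\varphi$ is the sum of $Z$ and an almost minimizer of $\cE$.

\begin{theorem}\label{thm:split}
Let $0\le b\le a^{3/2}$, and tilt the law of $\varphi$ by $\exp(b\sum\varphi_x)$. The tilted field can be realized as $Z+v$, with $v$ random, in such a way that
\begin{equation}\label{eq:split}
\ln\av{e^{b\sum\varphi_x}}_\Lambda+\EE\Big[\cE(\bar v)-b\sum\bar v_x+a^{3/2}|v-\bar v|_1\Big]\le\cE(u)+o(a^2|\Lambda|).
\end{equation}
\end{theorem}

Before the proof we bound the terms that couple $Z$ and $v$. Define
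\begin{gather*}
X_{1,x}=\tfrac13Z_x,\qquad X_{2,x}=\tfrac12\big(Z_x^2-\Gamma(x,x)\big),\\
X_{3,x}=\tfrac13\big(Z_x^3-3\Gamma(x,x)Z_x\big)+M_xZ_x .
\end{gather*}
Then for all real $t$,
\begin{equation}\label{eq:expand}
p_x(Z_x+t)=p_x(Z_x)+\frac{t^4}{12}+\frac{M_x}2t^2+\sum_{j=1}^3X_{j,x}t^{4-j}.
\end{equation}
For a random field $w$ on $\Lambda$, write
\[
\|w\|_r=\Big(\frac1{|\Lambda|}\EE\sum|w_x|^r\Big)^{1/r},\qquad
\Xi(w)=\frac{\EE[\cD(w)+|w|_4^4]}{a^2|\Lambda|}.
\]

\begin{lemma}\label{lem:cross}
For any bounded random field $w$, coupled with $Z$ in any way, and $j=1,2,3$,
\[
\Big|\EE\sum X_{j,x}w_x^{4-j}\Big|\le C\vartheta^{1/2}(1+\Xi(w))\,a^2|\Lambda| .
\]
\end{lemma}

\begin{proof}
Let $\ell_0$ be the power of $2$ in $[4/\gamma,8/\gamma)$. Put $\ell_k=2^k\ell_0$ and $t_k=\ell_k/\xi$ for $-1\le k\le k_*$, where $\ell_{k_*}=\xi$. For $k\ge0$ let $\Pi_k$ average over the dyadic cubes of side $\ell_k$, and let $\Pi_{-1}$ be the identity. Write $\Xi=\Xi(w)$. Lemma \ref{lem:poin} (i) and Jensen's inequality give
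\begin{equation}\label{eq:w}
\|\Pi_kw-\Pi_{k+1}w\|_2\le Ct_k(a\Xi)^{1/2},\qquad \|\Pi_kw\|_4\le a^{1/2}\Xi^{1/4}.
\end{equation}

Set $r_j=8/(2j-1)$. We claim that
\begin{equation}\label{eq:X}
\|\Pi_kX_j\|_{r_j}\le C\vartheta^{1/2}a^{j/2}t_k^{-3/8}.
\end{equation}
The $j$th Wick power of $Z$ has covariance $j!\,\Gamma(x,y)^j$. By Lemma \ref{lem:cov} (i), its average over a cube of level $k\ge0$ has variance at most $C(\vartheta at_k^{-1/4})^j$. The same holds at a single site with $k=-1$, because $g(0)\le C\vartheta a^{7/8}$ and $t_{-1}\le C\sqrt a$. For Gaussian polynomials of degree at most three, the $L^8$ norm is at most a constant times the $L^2$ norm \cite[Chapter 5]{J97}. This handles the Wick powers.

For the term $MZ$, use $|M_xM_y|\le(M_x^2+M_y^2)/2$. Its average over a cube $Q$ of level $k$ then has variance at most $C(M^2)_Q\,\vartheta at_k^{-1/4}$. Since $\|M\|_2\le Ca$ and $r_3\le2$, we obtain \eqref{eq:X}.

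Let $n=4-j$ and decompose
\[
w^n=(\Pi_{k_*}w)^n+\sum_{k=-1}^{k_*-1}\big[(\Pi_kw)^n-(\Pi_{k+1}w)^n\big].
\]
The $k$th bracket is constant on cubes of level $k$, so in its product with $X_j$ we may replace $X_j$ by $\Pi_kX_j$. We use
\[
|s^n-t^n|\le C|s-t|^{1/2}(|s|+|t|)^{n-1/2},\qquad \frac1{r_j}+\frac14+\frac{n-1/2}4=1 .
\]
By H\"older's inequality, \eqref{eq:w} and \eqref{eq:X}, the $k$th bracket contributes at most
\[
C\vartheta^{1/2}t_k^{1/8}\,\Xi^{(2n+1)/8}a^2|\Lambda| .
\]
The first term contributes at most $C\vartheta^{1/2}\Xi^{n/4}a^2|\Lambda|$. All these powers of $\Xi$ are less than one, and $\sum_kt_k^{1/8}\le C$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:split}}

\begin{proof}
Denote
\[
\cZ_b=\EE\exp\Big(-\cV(Z)+b\sum Z_x\Big),\qquad \cK=\EE\sum p_x(Z_x).
\]
The first term in \eqref{eq:split} equals $\ln\cZ_b-\ln\cZ_0$. By Lemmas \ref{lem:green} (ii) and \ref{lem:cov} (i), and by \eqref{eq:scales},
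\begin{equation}\label{eq:small}
\begin{gathered}
\EE(Z_x^6+\varepsilon Z_x^4+\varepsilon^5)=o(a^2),\\
\EE\big[(1+Z_x^2)\mathbf 1_{|Z_x|>\tau/2}\big]\le Ce^{-c/\sqrt\omega}=o(a^2).
\end{gathered}
\end{equation}

\emph{Step 1.} Shift $\eta^0$ by the deterministic vector $\theta=(1-R)u$. This shifts $Z$ by $Ju$, and Jensen's inequality gives
\[
-\ln\cZ_0\le\EE\cV(Z+Ju)+\tfrac12\big((1-zJ)u,e(J)u\big).
\]
By \eqref{eq:EL}, uniformly on $\Lambda$,
\[
Ju=u+O(a^{3/2}),\qquad (1-zJ)u=O(a^{3/2}),\qquad e(J)u=u+O(\omega\sqrt a).
\]
So the last inner product equals $a|u|_2^2+\cD(u)+o(a^2|\Lambda|)$. The fields $X_j$ are centered. Hence \eqref{eq:V}, \eqref{eq:expand}, \eqref{eq:small} and Lemma \ref{lem:cov} (ii) yield the first bound in
\begin{equation}\label{eq:upper}
-\ln\cZ_0\le\cK+\cE(u)+o(a^2|\Lambda|),\qquad -\ln\cZ_b\le\cK+o(a^2|\Lambda|).
\end{equation}
The second follows from Jensen's inequality without a shift.

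\emph{Step 2.} Let $\nu$ be the tilted law of $\eta$ and let $\operatorname{Ent}(\nu)$ be its entropy relative to the law of $\eta^0$. This is finite, since $\nu$ is a finite mixture of Gaussian laws. Talagrand's inequality \cite{T96} states that $\nu$ can be realized as the law of $\eta^0+\theta$, where $\theta$ is random and $\EE(\theta,\cA\theta)\le2\operatorname{Ent}(\nu)$. Put $v=(1-R)^{-1}J\theta$. By Lemma \ref{lem:density} and $\EE Z=0$,
\begin{equation}\label{eq:tal}
\begin{split}
-\ln\cZ_b&=\EE\Big[\cV(Z+v)-b\sum v_x\Big]+\operatorname{Ent}(\nu)\\
&\ge\EE\Big[\cV(Z+v)-b\sum v_x+\frac12(\theta,\cA\theta)\Big].
\end{split}
\end{equation}
On $[-1,1]$ we have $e(\lambda)\ge(1-C\omega)\lambda^2$. Truncation does not increase $\cD$, so
\begin{equation}\label{eq:CM}
(\theta,\cA\theta)\ge(1-C\omega)(v,(1-zJ)v)\ge(1-C\omega)\big(a|\bar v|_2^2+\cD(\bar v)\big).
\end{equation}

Next we have
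\[
\begin{split}
h_x(Z_x+v_x)-bv_x\ge{}& h_x(Z_x+\bar v_x)-b\bar v_x+a^{3/2}|v_x-\bar v_x|\\
&-C(1+Z_x^2)\mathbf 1_{|Z_x|>\tau/2}.
\end{split}
\]
Indeed, if $v_x>\tau$, integrate $h_x'$ from $Z_x+\tau$ to $Z_x+v_x$. By \eqref{eq:h} the integrand is at least $2a^{3/2}$ outside $[Z_x+\tau,\tau/2)$. That interval is empty unless $Z_x<-\tau/2$, and on it we use $|h_x'(t)|\le C|t|$. The case $v_x<-\tau$ is symmetric. Again by \eqref{eq:h},
\[
h_x(Z_x+\bar v_x)\ge p_x(Z_x+\bar v_x)-C(Z_x^6+\varepsilon Z_x^4)-C(\tau^2+\varepsilon)\bar v_x^4 .
\]
Insert these two bounds, \eqref{eq:V} and \eqref{eq:CM} into \eqref{eq:tal}. Then apply \eqref{eq:expand}, \eqref{eq:small}, Lemma \ref{lem:cov} (ii) and Lemma \ref{lem:cross}. We obtain
\begin{equation}\label{eq:lower}
\begin{split}
-\ln\cZ_b\ge{}&\cK+\EE\Big[\cE(\bar v)-b\sum\bar v_x+a^{3/2}|v-\bar v|_1\Big]\\
&-o(1)\,(1+\Xi(\bar v))\,a^2|\Lambda| .
\end{split}
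\end{equation}

\emph{Step 3.} The expectation in \eqref{eq:lower} is at least $(\Xi(\bar v)/24-C)a^2|\Lambda|$. The second bound in \eqref{eq:upper} therefore gives $\Xi(\bar v)\le C$. Now \eqref{eq:split} follows from \eqref{eq:lower} and the first bound in \eqref{eq:upper}.
\end{proof}

\section{Block magnetizations}\label{sec:block}

Since $J^2=(1-R)-(1-\beta J)$, definition \eqref{eq:phi} gives
\[
\varphi=\sigma-(1-\beta J)(1-R)^{-1}\sigma+(1-R)^{-1}J\mathsf n .
\]
By Lemma \ref{lem:ct}, $|(1-R)^{-1}\sigma|_\infty\le C$. For a cube $B\subset\Lambda$ of side $\ell\ge\xi$ we have $|(1-\beta J)\mathbf 1_B|_1\le C(\omega+(\gamma\ell)^{-1})|B|$. Hence
\begin{equation}\label{eq:compare}
|\varphi_B-\sigma_B-\mathsf g_B|\le C(\omega+(\gamma\ell)^{-1}),
\end{equation}
where $\mathsf g=(1-R)^{-1}J\mathsf n$. The variable $\mathsf g_B$ is centered Gaussian, is independent of $\sigma$, and has variance at most $4/|B|=o(a)$.

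Fix $\delta\in(0,1/100]$ and put $b_\delta=\delta^2a^{3/2}$.

\begin{lemma}\label{lem:field}
For small $\gamma$ we have $m(\beta,b_\delta)\le(1+2\delta)m_a$. Consequently, for every finite $\Lambda'\subset\ZZ^d$ and every $f:\Lambda'\to[0,b_\delta]$,
\begin{equation}\label{eq:laplace}
\ln\av{e^{(f,\sigma)}}_{\Lambda'}\le(1+2\delta)m_a|f|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Take $b=\delta a^{3/2}$. Since $(t^2-m_a^2)^2\ge3a(|t|-m_a)^2$, every $w\in\RR^\Lambda$ satisfies
\[
\cE(w)-b\sum w_x\ge-\big(m_a^4/12+bm_a+b^2/a\big)|\Lambda| .
\]
Keep $\gamma$ fixed and let $\Lambda\uparrow\ZZ^d$ through admissible cubes. Lemma \ref{lem:profile}, used with arbitrarily small values of its parameter, shows that $\cE(u)/|\Lambda|\to-m_a^4/12$. Apply Theorem \ref{thm:split}, then \eqref{eq:compare} with $B=\Lambda$, and Jensen's inequality in $\mathsf g$. Since $b\omega=o(a^2)$, we get
\[
\limsup_{\Lambda\uparrow\ZZ^d}|\Lambda|^{-1}\ln\av{e^{b\sum\sigma_x}}_\Lambda\le bm_a+b^2/a+o(a^2).
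\]
The logarithm equals $\int_0^b\sum\av{\sigma_x}_{\Lambda,s}\,ds$. So by (F1) the left side is at least $(b-b_\delta)m(\beta,b_\delta)$. Thus
\[
m(\beta,b_\delta)\le\frac{1+\delta/\sqrt3+o(1)}{1-\delta}\,m_a\le(1+2\delta)m_a .
\]
By (F1), the derivative of $t\mapsto\ln\av{e^{t(f,\sigma)}}_{\Lambda'}$ on $[0,1]$ is at most $m(\beta,b_\delta)|f|_1$. This gives \eqref{eq:laplace}.
\end{proof}

\begin{lemma}\label{lem:two}
There is an integer $L=L(\delta)$ with the following property. Let $\Lambda$ be an admissible box formed by two adjacent cubes $B,B'$ of side $L\xi$. With $\av\cdot_\Lambda$-probability tending to one, there is $s\in\{\pm1\}$ such that
\begin{equation}\label{eq:two}
|\sigma_B-sm_a|\le2\delta m_a,\qquad |\sigma_{B'}-sm_a|\le2\delta m_a .
\end{equation}
\end{lemma}

\begin{proof}
Take $K$ from Lemma \ref{lem:profile} and fix $L\ge4K$. Theorem \ref{thm:split} with $b=0$ gives
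\[
\EE[\cE(\bar v)-\cE(u)]=o(a^2|\Lambda|),\qquad \EE|v-\bar v|_1=o(\sqrt a\,|\Lambda|).
\]
Put $w=\bar v/u$. By \eqref{eq:LM} and the lower bound for $u$ on $\Lambda^\circ$,
\[
\EE\sum_{x,y\in\Lambda^\circ}J(x-y)(w_x-w_y)^2=o(a|\Lambda|),\qquad
\EE\sum_{x\in\Lambda^\circ}(|w_x|-1)^2=o(|\Lambda|).
\]
The constant in Lemma \ref{lem:poin} (i) for $\Lambda^\circ$ is at most $CL^2/a$. So if $s$ is the sign of the average $w_{\Lambda^\circ}$, then $\EE\sum_{x\in\Lambda^\circ}(w_x-s)^2=o(|\Lambda|)$.

On $\Lambda^\circ$ we have $|\bar v-sm_a|\le(\delta+|w-s|)m_a$. The set $\Lambda\setminus\Lambda^\circ$ has at most $CK|\Lambda|/L$ points, and there $|\bar v-sm_a|\le2m_a+|\bar v^2-u^2|^{1/2}$. By \eqref{eq:LM} the last term has expected average $o(\sqrt a)$ over $\Lambda$. Finally, $\EE Z_B^2\le C\vartheta a$ by Lemma \ref{lem:cov} (i). Together with \eqref{eq:compare}, these bounds give
\[
|\sigma_B-sm_a|\le(\delta+CK/L+r)m_a,
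\]
where $r\to0$ in probability. The same holds for $B'$. Choose $L$ so that $CK/L\le\delta/2$.
\end{proof}

\section{The critical temperature}\label{sec:crit}

Tile $\ZZ^d$ by admissible cubes of side $L\xi$, to be called \emph{blocks}. A set of sites is \emph{heavy} in a block $B$ if it contains at least $(1-2\delta)m_a|B|$ points of $B$. In a random cluster configuration, a set is \emph{connected} if the open edges between its points connect it.

Two adjacent blocks $B,B'$ are \emph{linked} if some connected subset of $B\cup B'$ is heavy in both. A block $B$ is \emph{crowded} if the union of $B$ and its adjacent blocks contains two disjoint connected sets that are heavy in $B$. Both events are increasing and depend on finitely many edges.

\begin{lemma}\label{lem:perc}
There are numbers $\pi_\gamma\to0$ such that the following hold under $\PP_{\ZZ^d}$ for all $n\ge1$.

{\rm(i)} Any $n$ disjoint pairs of adjacent blocks are all unlinked with probability at most $\pi_\gamma^n$.

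{\rm(ii)} Any $n$ distinct blocks are all crowded with probability at most $\pi_\gamma^n$.
\end{lemma}

\begin{proof}
It suffices to prove both bounds under $\PP_{\Lambda'}$ for all large finite $\Lambda'$.

(i) By the domination in (F2), we only need to show that $B$ and $B'$ are linked with $\PP_{B\cup B'}$-probability tending to one. By Lemma \ref{lem:two}, with probability tending to one the edge configuration is such that \eqref{eq:two} has conditional probability at least $0.9$. Fix such a configuration. Then
\[
m_a^{-1}(\sigma_B,\sigma_{B'})=\sum_{\mathcal C}s_{\mathcal C}(\alpha_{\mathcal C},\alpha'_{\mathcal C}),\qquad
(\alpha_{\mathcal C},\alpha'_{\mathcal C})=\frac{(|\mathcal C\cap B|,|\mathcal C\cap B'|)}{m_a|B|},
\]
where $\mathcal C$ runs over the components and the $s_{\mathcal C}$ are independent uniform signs.

Suppose that $\alpha_{\mathcal C}\le2\delta$ for all $\mathcal C$. The first coordinate has variance at least $1/2$. By the Berry--Esseen theorem, its distribution function is within $3\delta$ of the Gaussian one with the same variance. It then lies within $2\delta$ of $\{\pm1\}$ with probability at most $17\delta<0.9$, a contradiction.

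So some component has $\alpha_{\mathcal C}>2\delta$. With probability at least $0.8$, \eqref{eq:two} holds both before and after flipping $s_{\mathcal C}$. The flip moves the first coordinate by more than $4\delta$, so it changes $s$. Hence $\alpha_{\mathcal C},\alpha'_{\mathcal C}\ge1-2\delta$, and the blocks are linked.

(ii) Let $f=b_\delta$ on the $n$ blocks and $f=0$ elsewhere. By (F2), $\av{e^{(f,\sigma)}}_{\Lambda'}$ is the expectation of $\prod_{\mathcal C}\cosh(\sum_{x\in\mathcal C}f_x)$. If all $n$ blocks are crowded, then at most $2n$ components together contain at least $2(1-2\delta)m_a|B|$ points of each block. In that case the product is at least $4^{-n}\exp(2(1-2\delta)m_ab_\delta|B|n)$. By \eqref{eq:laplace} the probability is at most
\[
\big[4\exp\big(-(1-6\delta)m_ab_\delta|B|\big)\big]^n .
\]
Finally, $m_ab_\delta|B|\ge\delta^2a^2\xi^d\ge\delta^2/\vartheta\to\infty$.
\end{proof}

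\begin{theorem}\label{thm:mag}
Under assumptions {\rm(H1)} and {\rm(H2)}, we have $m^*(\beta_0+a)=(1+o(1))\sqrt{3a}$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:field} gives $m^*(\beta)\le(1+2\delta)m_a$.

For the lower bound, consider the blocks in a two dimensional coordinate plane through a block $B_0$. They form a copy of $\ZZ^2$. Call an edge of this lattice \emph{good} if its two blocks are linked and neither is crowded, and \emph{bad} otherwise.

Suppose $n$ given edges are all bad. Then either they include at least $n/14$ disjoint unlinked pairs, or at least $n/8$ of their endpoints are crowded. By Lemma \ref{lem:perc} this has probability at most $2\cdot4^n\pi_\gamma^{n/14}$. At most $n3^n$ dual circuits of length $n$ surround $B_0$. So with probability tending to one, $B_0$ lies on an infinite path of good edges.

The linking sets of two consecutive good edges must intersect, since their common block is not crowded. Hence the path produces an infinite component that is heavy in $B_0$. By translation invariance and (F2),
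\[
m^*(\beta)\ge\PP_{\ZZ^d}(0\leftrightarrow\infty)\ge(1-o(1))(1-2\delta)m_a .
\]
Since $\delta$ is arbitrarily small, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:main}
Under assumption {\rm(H1)}, we have $|\beta_c(\gamma)-\beta_0|\le Ca_\gamma$ for all small $\gamma$; that is, \eqref{eq:intro} holds. Moreover,
\[
m^*(\beta)=(1+o(1))\sqrt{3(\beta-\beta_c(\gamma))}
\]
whenever $\gamma\to0$, $\beta-\beta_c(\gamma)\to0$ and $(\beta-\beta_c(\gamma))/a_\gamma\to\infty$.
\end{theorem}

\begin{proof}
Suppose $(\beta_c-\beta_0)/a_\gamma\to\infty$ along a sequence $\gamma\to0$. Then $a=\min\{(\beta_c-\beta_0)/2,\sqrt{a_\gamma}\}$ satisfies (H2), while $m^*(\beta_0+a)=0$. This contradicts Theorem \ref{thm:mag}.

Suppose instead that $(\beta_0-\beta_c)/a_\gamma\to\infty$ along a sequence. Then $a=(a_\gamma(\beta_0-\beta_c))^{1/2}$ satisfies (H2) and $a=o(\beta_0-\beta_c)$. But (F3) gives $m^*(\beta_0+a)^2\ge(\beta_0-\beta_c)/2$, which again contradicts Theorem \ref{thm:mag}.

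This proves the first assertion. The second follows from it and Theorem \ref{thm:mag}.
\end{proof}

\begin{remark}
(i) We have $D_\gamma\to D=\int|x|^2\mathsf J(x)\,dx$, so $c_*=2/(\pi D)$. If $\mathsf J$ is Lipschitz, or is uniform on a ball or a cube, then $D_\gamma=D+O(\gamma)$ and $D$ may replace $D_\gamma$ in \eqref{eq:intro}. For $d\ge3$, Lemma \ref{lem:poin} (ii) and dominated convergence give $\gamma^{-d}(\beta_c(\gamma)-1)\to\sum_{n\ge2}\mathsf J^{*n}(0)$.

(ii) For $d=2$ the error in \eqref{eq:intro} cannot be $o(\gamma^2)$ for every $\mathsf J$. Indeed, the pairs $(\mathsf J,\gamma)$ and $(4\mathsf J(2\,\cdot),\gamma/2)$ define the same model, while their values of $\beta_0$ differ by $2\gamma^2\ln2/(\pi D_\gamma)$.
\end{remark}

\section{Conclusion}

Two questions are left open. For $d=2$ one expects the coefficient of $\gamma^2$ to be determined by the kernel and the critical mass of the $\phi^4_2$ theory. For $d\ge3$ the exponent $8d/7$ comes from our estimates and is not expected to be sharp.

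\section*{Appendix A}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\begin{proof}[Proof of Lemma \ref{lem:poin}]
By (H1) there is a cube $\{t:|t-p|_\infty\le r\}\subset(0,1)^d$ on which $\mathsf J\ge c$. The same bound holds on its reflections. Let $x,y\in Q$ with $|x-y|_\infty\le r/(2\gamma)$. Choose the reflection $p'$ of $p$ that points from $x$ toward the center of $Q$ in each coordinate. Every lattice point $t$ with $|t-x-p'/\gamma|_\infty\le r/(2\gamma)$ lies in $Q$ and satisfies $J(t-x),J(t-y)\ge c\gamma^d$. Hence
\begin{equation}\label{eq:J2}
J_Q^2(x,y)\ge c\gamma^d\qquad\text{for } x,y\in Q,\ |x-y|_\infty\le r/(2\gamma).
\end{equation}

(i) Cut $Q$ into a grid of cells with sides between $r/(10\gamma)$ and $r/(4\gamma)$. By \eqref{eq:J2},
\[
\begin{split}
&\sum_{S}\sum_{x\in S}(w_x-w_S)^2+\gamma^{-d}\sum_{S\sim S'}(w_S-w_{S'})^2\\
&\qquad\le C\sum_{x,y\in Q}J_Q^2(x,y)(w_x-w_y)^2\le C\sum_{x,y\in Q}J(x-y)(w_x-w_y)^2,
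\end{split}
\]
where $S$ runs over cells and $S\sim S'$ over adjacent cells. The grid has at most $C\gamma\ell$ cells per side. Its nearest neighbor Poincar\'e inequality, applied to the cell averages, gives (i).

(ii) By \eqref{eq:J2},
\[
1-\hat J(k)^2\ge c\gamma^d\sum_{|x|_\infty\le r/(2\gamma)}(1-\cos k\cdot x)\ge c\min(1,|k|^2/\gamma^2).
\]
For $n\ge2$, split $\int|\hat J|^n$ at $|k|=\gamma$. The inner part is at most $C\gamma^dn^{-d/2}$. The outer part is at most $e^{-c(n-2)}\int\hat J^2\le C\gamma^de^{-cn}$. The case $n=1$ is the bound $J\le C\gamma^d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:green}]
(i) We have $\hat g=\hat J^2/(a+z(1-\hat J))$. This is at most $C\hat J^2$ for $|k|>\gamma$, and at most $C/(a+|k|^2/\gamma^2)$ for $|k|\le\gamma$. So $\int\hat g^{8/7}$ is at most $C\gamma^2a^{-1/7}$ if $d=2$, and at most $C\gamma^d$ if $d\ge3$. By the Hausdorff--Young inequality,
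\[
\ell^{-d/8}|g|_8\le\begin{cases}C\gamma^2(\gamma\ell\sqrt a)^{-1/4},&d=2,\\ C\gamma^d(\gamma\ell)^{-d/8},&d\ge3.\end{cases}
\]
Since $\gamma\ell\ge1$, (i) follows.

(iii) Let $G_0=\sum_{n\ge0}z^nJ^{*n}(0)=1+z^2g(0)$. We use the bound
\begin{equation}\label{eq:sum}
\gamma^d\sum_{n\ge2}z^nn^{-d/2}(na)^{1/8}\le C\vartheta a,
\end{equation}
which for $d\ge3$ also holds without the factor $z^n$.

If $d\ge3$, then $1-z^n\le(na)^{1/8}$ gives $|G_0-\beta_0|\le C\vartheta a$. If $d=2$, then $1-\hat J(\gamma p)=D_\gamma|p|^2/4+O(|p|^4)$ for $|p|\le1$, and hence
\[
z^2\hat g(\gamma p)=(a+D_\gamma|p|^2/4)^{-1}+O(1).
\]
The region $|k|>\gamma$ contributes $O(\gamma^2)$ to $g(0)$. Therefore
\[
G_0=1+\frac{\gamma^2}{\pi D_\gamma}\ln\frac1a+O(\gamma^2)=\beta_0+O\Big(a\vartheta\ln\frac1\vartheta\Big).
\]
In both cases $G_0=\beta_0+o(a)$.

Now let $t_x=\operatorname{dist}_\infty(x,\Lambda^c)/\xi$. The difference $G_0-G_\Lambda(x,x)$ is the sum over $n\ge2$ of $z^n$ times the probability that the $J$-walk from $x$ leaves $\Lambda$ and is back at $x$ at time $n$. Such a loop, or its reversal, leaves $\Lambda$ within $\lceil n/2\rceil$ steps. By Kolmogorov's maximal inequality and Lemma \ref{lem:poin} (ii), the probability is at most
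\[
C\gamma^dn^{-d/2}\min(1,na/t_x^2)\le C\gamma^dn^{-d/2}(na)^{1/8}t_x^{-1/4}.
\]
By \eqref{eq:sum}, $0\le G_0-G_\Lambda(x,x)\le C\vartheta at_x^{-1/4}$. Since $\sum t_x^{-1/2}\le C|\Lambda|$, (iii) follows.

(ii) Lemma \ref{lem:poin} (ii) gives $g(0)\le C\gamma^2\ln(1/a)$ for $d=2$ and $g(0)\le C\gamma^d$ for $d\ge3$. This implies the first two bounds. The third follows from $z^2g(0)=\beta_0-1+o(a)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ct}]
Let $N=T^{1/2}HT^{1/2}$. The spectrum of $1-N$ lies in $[1/2,C_1]$ for a constant $C_1$, and
\[
(1-HT)^{-1}=1+HT+HT^{1/2}(1-N)^{-1}T^{1/2}HT .
\]
Expand $(1-N)^{-1}=C_1^{-1}\sum_{n\ge0}(1-(1-N)/C_1)^n$. The $n$th power has operator norm at most $e^{-cn}$ and range at most $2n/\gamma$. The rows and columns of $H$ have $\ell^2$ norm at most $C\varepsilon$. So the $n$th term contributes at most $C\varepsilon^2e^{-cn}$ to the $(x,y)$ entry, and contributes nothing unless $|x-y|_\infty\le2(n+2)/\gamma$. Summing over $n$ proves the lemma.
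\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cavity}]
We pass from $0$ to $q$ one coordinate at a time. Consider the step at site $x$, when the other means are $q'_y\in\{0,q_y\}$. For $y\ne x$ put $\zeta_y=\sigma_y-q'_y$ and $T_y=1-(q'_y)^2$, and put $\zeta_x=T_x=0$. Let $\av\cdot'$ be the product law of $(\sigma_y)_{y\ne x}$ with means $q'$, tilted by $\exp((\zeta,R\zeta)/2)$. Denote
\[
Y=R\zeta,\qquad T=\operatorname{diag}(T_y),\qquad S_T=(1-RT)^{-1}R .
\]
Then $|Y|_\infty\le C$, and Lemma \ref{lem:ct} gives $|S_T(y,y')|\le C\varepsilon^2e^{-c\gamma|y-y'|}$.

\emph{Step 1: conditional expectations.} For $y\ne x$, the conditional mean of $\zeta_y$ given the other spins is
\[
\bar\zeta_y=\tanh\Big(\tanh^{-1}q'_y+\sum_{y'\ne y}R(y,y')\zeta_{y'}-R(y,y)q'_y\Big)-q'_y .
\]
The conditional variance is $V_y=1-(q_y'+\bar\zeta_y)^2$. Put $\bar\zeta_x=V_x=0$. The argument of $\tanh$ is $\tanh^{-1}q'_y+Y_y+O(\varepsilon^2)$. So for some random $\tilde T_y\in[0,1]$,
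\begin{equation}\label{eq:cond}
\begin{gathered}
\bar\zeta_y=\tilde T_yY_y+O(\varepsilon^2)=T_yY_y+O(Y_y^2+\varepsilon^2),\\
V_y=T_y+O(|Y_y|+\varepsilon^2).
\end{gathered}
\end{equation}
For a function $f$ of the spins let $\partial_yf=(f|_{\sigma_y=1}-f|_{\sigma_y=-1})/2$. Let $w$ be a deterministic vector with $|w|_\infty\le C\varepsilon^2$ and $|w|_1\le C$, and put $N_w=(w,\zeta-\bar\zeta)$. Conditioning on all spins but one gives
\begin{equation}\label{eq:stein}
\av{N_wf}'=\sum_yw_y\av{V_y\partial_yf}' .
\end{equation}
Since $|\partial_y\bar\zeta_{y'}|\le|R(y',y)|$, we have $|\partial_yN_w|\le C\varepsilon^2$. Taking $f=N_w$ and then $f=N_w^3$ in \eqref{eq:stein}, we obtain
\[
\av{N_w^2}'\le C\varepsilon^2,\qquad \av{N_w^4}'\le C\varepsilon^2\av{N_w^2+\varepsilon^4}'\le C\varepsilon^4 .
\]

\emph{Step 2: moments of $Y_x$.} The first expansion in \eqref{eq:cond} gives
\[
Y=(1-R\tilde T)^{-1}\big(R(\zeta-\bar\zeta)+O(\varepsilon^2)\big).
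\]
The bound in Lemma \ref{lem:ct} is deterministic, and each coordinate of $R(\zeta-\bar\zeta)$ has the form $N_w$. By Minkowski's inequality, $\av{Y_y^4}'\le C\varepsilon^4$ for all $y$.

The second expansion in \eqref{eq:cond} now gives $Y_x=N_w+r$, with $w=S_T(x,\cdot)$ and $\av{r^2}'\le C\varepsilon^4$. In particular, $\av{rY_x^k}'=O(\varepsilon^{2+k})$ for $k=0,1,2$. For $y\neq x$ we have $\partial_yY_x=R(x,y)$ and $\partial_y(Y_x^2)=2R(x,y)Y_x+O(\varepsilon^4)$. Apply \eqref{eq:stein} with $f=1,Y_x,Y_x^2$ in turn, using \eqref{eq:cond} for $V_y$. This yields
\begin{equation}\label{eq:mom}
\av{Y_x}'=O(\varepsilon^2),\qquad \av{Y_x^2}'=(S_TTR)(x,x)+O(\varepsilon^3),\qquad \av{Y_x^3}'=O(\varepsilon^4).
\end{equation}
For the last bound we used $\av{V_yY_x}'=T_y\av{Y_x}'+O(\varepsilon^2)=O(\varepsilon^2)$.

\emph{Step 3: changing one mean.} Let $\kappa=R(x,x)=O(\varepsilon^2)$ and $\Psi(s)=\av{\exp(sY_x+\kappa s^2/2)}'$. Put $\Phi(t)=\EE\Psi(\sigma_x-t)$, where $\sigma_x=\pm1$ has mean $t$. The step at $x$ changes $F$ by $\ln\Phi(q_x)-\ln\Phi(0)$.

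On $[-2,2]$ the fourth derivative of $\Psi$ is $O(\av{Y_x^4}'+\varepsilon^4)=O(\varepsilon^4)$. By \eqref{eq:mom} and the identity $S_TTR+R=S_T$,
\begin{gather*}
\Psi''(0)=\av{Y_x^2}'+\kappa=S_T(x,x)+O(\varepsilon^3),\\
\Psi'''(0)=\av{Y_x^3+3\kappa Y_x}'=O(\varepsilon^4).
\end{gather*}
So $\Psi$ differs from its quadratic Taylor polynomial by $O(\varepsilon^4)$ in $C^1[-2,2]$. The variable $\sigma_x-t$ has mean zero and variance $1-t^2$. Hence $\Phi(0)=1+O(\varepsilon^2)$ and
\begin{equation}\label{eq:step}
\ln\Phi(t)-\ln\Phi(0)=-\tfrac12t^2S_T(x,x)+O(\varepsilon^3t^2+\varepsilon^4|t|).
\end{equation}
The error is at most $C\varepsilon(t^4+\varepsilon^4)$.

Finally, $S_1(x,x)=\rho_x$ and $S_T-S_1=S_T(T-1)S_1$. Therefore
\[
|S_T(x,x)-\rho_x|\le C\varepsilon^4\Big(1+\sum_ye^{-c\gamma|x-y|}q_y^2\Big).
\]
After multiplication by $q_x^2$ and summation over $x$, this is at most $C\varepsilon^2\sum(q_x^4+\varepsilon^4)$. Summing \eqref{eq:step} with $t=q_x$ over all sites proves the lemma.
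\end{proof}

\end{document}
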